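\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{plain}
\newtheorem*{TheoA}{Theorem A}
\newtheorem*{TheoB}{Theorem B1}
\newtheorem*{TheoBB}{Theorem B2}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Mp}[1]{\mathrm{M}_{#1}}
\newcommand{\lip}{\mathrm{lip}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\n}{\mathrm{n}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{Dimension-free operator Lipschitz estimates}
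\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Lipschitz functions of $n$ commuting operators are Lipschitz in noncommutative $L_p$, with a constant which is independent of $n$ and has optimal growth in $p$. The weak type $(1,1)$ endpoint holds with an absolute constant. In both inequalities the perturbation is measured by its Euclidean length. We also obtain a Grothendieck-Haagerup criterion for Schatten classes in which Lipschitz vectors replace bounded ones. It extends Arazy's divided differences to Hilbert spaces, and it gives a dimension-free criterion of H\"ormander-Mikhlin type and an $L_p$-comparison principle for L\'evy generators.
\end{abstract}

\maketitle

\section*{\bf \large Introduction}

A symbol $M: \Omega \times \Omega \to \C$ acts by entrywise multiplication on matrices indexed by $\Omega$, and the resulting map $S_M$ is its Schur multiplier. The multipliers bounded in the operator norm are completely understood. By the theorem of Grothendieck and Haagerup \cite[Chapter 5]{Pi}, their symbols are the kernels $\la a_j, b_k \ra$ with $a$ and $b$ bounded Hilbert-valued functions. The Schatten classes $S_p$ with $1<p<\infty$ admit many more, and the most influential examples come from perturbation theory. Potapov and Sukochev \cite{PS} proved Arazy's conjecture that the divided differences of a Lipschitz function on the line are $S_p$-multipliers. This solved Krein's problem in the form
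$$\|f(A) - f(B)\|_p \le c_p \|f\|_\lip \|A-B\|_p.$$
The best constant has order $p^* = \max\{p, \frac{p}{p-1}\}$ by \cite{CMPS}. The weak type $(1,1)$ endpoint, conjectured by Nazarov and Peller \cite{NP}, was established in \cite{CPSZ}. These three theorems have versions for functions of $n$ commuting operators \cite{KPSS,CMPS,CSZ}, with constants that depend on $n$. Vector-valued functions were studied in \cite{CJSZ} under assumptions of H\"ormander-Mikhlin type.

The work of Gonz\'alez-P\'erez, Parcet, P\'erez Garc\'ia and Ricard \cite{GPPR} suggests that the dimension should play no role. They proved dimension-free estimates for the Riesz-Schur transforms attached to vectors $u_j$ in a Hilbert space. They deduced that
$$M(j,k) = \frac{\|\Lambda(u_j) - \Lambda(u_k)\|}{\|u_j - u_k\|}$$
is an $S_p$-multiplier for every bounded \emph{linear} map $\Lambda$. They also proposed to view such symbols as Hilbert-valued divided differences, open to further generalization \cite[Remark 3.5]{GPPR}. The natural question is whether the Lipschitz theory itself holds over a Hilbert space, for nonlinear maps. We show that it does, with the optimal constants and up to the endpoint.

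\begin{TheoA}
Let $(\M,\tau)$ be a semifinite von Neumann algebra. Let $A = (A_1, \ldots, A_n)$ and $B = (B_1, \ldots, B_n)$ be two tuples of self-adjoint elements of $\M$, each of them commutative, and put
$$|A-B| = \Big( \sum_{i=1}^n (A_i - B_i)^2 \Big)^{\frac12}.$$
If $f: \R^n \to \R$ is Lipschitz for the Euclidean distance and $1<p<\infty$, then
\begin{align*}
\big\| f(A) - f(B) \big\|_{1,\infty} & \le C \, \|f\|_\lip \, \big\| \, |A-B| \, \big\|_1, \\
\big\| f(A) - f(B) \big\|_{p} & \le C \, p^* \|f\|_\lip \, \big\| \, |A-B| \, \big\|_p,
\end{align*}
where $C$ is an absolute constant.
\end{TheoA}

No relation is assumed between $A$ and $B$. When they commute with each other, Theorem A follows from the pointwise inequality $|f(x)-f(y)| \le \|f\|_\lip |x-y|$, and it may be read as the noncommutative form of that inequality. The order $p^*$ is optimal already for $n=1$.

The proof uses no singular integrals. Its first tool is an operator form of the obstacle decomposition of Ouyang, Spector and Stockdale \cite{OSS}, who solved with it Stein's weak type problem for the Euclidean Riesz transforms. This tool alone gives a bound in terms of $\sum_i \|A_i - B_i\|_1$, which can be $\sqrt{n}$ times larger than the Euclidean length. The obstruction is that differentiation preserves the support of a function, while the divergence of a column of operators can have much larger rank than the column. We remove it with a div-curl lemma: the divergence of a column of small rank is close in $L_2$ to an operator of small rank, and the distance is controlled by the curl.

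We next turn to general symbols. Call a pseudometric $d$ on $\Omega$ \emph{Hilbertian} when $d(j,k) = \|u_j - u_k\|$ for some vectors in a Hilbert space. We write $\|M\|_{\Mp{p}}$ for the norm of $S_M$ on matrices with entries in an arbitrary semifinite $L_p$-space. It dominates the cb-norm on $S_p(\Omega)$. Throughout, $\frac00 = 0$.

\begin{TheoB}
Let $d$ be a Hilbertian pseudometric on $\Omega$ and $1<p<\infty$. The following hold with absolute constants.
\begin{itemize}
\item[i)] \emph{Lipschitz Grothendieck-Haagerup criterion.} Let $a,b$ be Lipschitz maps from $(\Omega,d)$ into a Hilbert space and let $\alpha, \beta: \Omega \to \C$ be arbitrary. Consider
$$M(j,k) = \frac{\la a_j, b_k \ra + \alpha_j + \beta_k}{d(j,k)^2},$$
where the numerator vanishes whenever $d(j,k)=0$. Then $M$ is an $S_p$-multiplier if and only if it is bounded, and
$$\|M\|_{\Mp{p}} \lesssim (p^*)^5 \big( \|M\|_\infty + \|a\|_\lip \|b\|_\lip \big).$$
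\item[ii)] \emph{Divided differences over a Hilbert space.} If $f$ is a real Lipschitz function and $\Phi$ is a Hilbert-valued Lipschitz map on $(\Omega,d)$, then
$$\Big\| \frac{f(j) - f(k)}{d(j,k)} \Big\|_{\Mp{p}} \lesssim p^* \|f\|_\lip, \qquad \Big\| \frac{\|\Phi(j) - \Phi(k)\|}{d(j,k)} \Big\|_{\Mp{p}} \lesssim (p^*)^3 \|\Phi\|_\lip.$$
\end{itemize}
\end{TheoB}

For the discrete metric, with rows and columns placed in disjoint parts of $\Omega$, part i) returns the Grothendieck-Haagerup symbols. For other metrics it allows a singularity along the diagonal, at every scale. It covers second order Taylor remainders, which leads to a dimension-free commutator expansion. It also shows that a quotient of two real conditionally negative kernels is an $S_p$-multiplier as soon as it is bounded. In particular, a pointwise inequality between the symbols of two symmetric L\'evy generators implies the same inequality between the generators in $L_p$, up to a constant depending only on $p$. The martingale method of Ba\~nuelos and Bogdan \cite{BB} gives this when one L\'evy measure is dominated by the other.

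Our last result reduces $S_p$-boundedness to the Grothendieck-Haagerup condition at each scale.

\begin{TheoBB}
Let $d$ be a Hilbertian pseudometric on $\Omega$ and $0 < \theta \le 1$. For $m \in \Z$, let $M_m(j,k) = \la a^m_j, b^m_k \ra$ with vectors of norm at most $1$ such that
\begin{gather*}
\|a_j^m - a_k^m\| + \|b_j^m - b_k^m\| \le \big( 2^{-m} d(j,k) \big)^\theta, \\
|M_m(j,k)| \le \min \big\{ 2^{-m} d(j,k), \, 2^m / d(j,k) \big\}^\theta.
\end{gather*}
Then $\|\sum_m M_m\|_{\Mp{p}}$ is bounded for $1<p<\infty$ by a constant depending only on $p$ and $\theta$.
\end{TheoBB}

In a fixed Euclidean space, criteria of H\"ormander-Mikhlin type for Schur multipliers are proved in \cite{CGPT,GPPR}, and their weak type endpoint is proved in \cite{Ti}. Theorem B2 does not aim at their optimal smoothness. Its point is that it needs no dimension and no doubling condition.

\section{\bf \large Commutators and Hilbertian metrics}

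\subsection{Ranks and square functions}

Our references for noncommutative $L_p$-spaces are \cite{FK,PX}. Matrix algebras over $(\M,\tau)$ carry the trace $\tau \otimes \mathrm{tr}$, still denoted by $\tau$. We put $\la x,y \ra = \tau(x^*y)$ and $e^\perp = 1-e$. The symbol $\lesssim$ hides an absolute constant, and $\lesssim_p$ a constant depending only on $p$. Let
$$\n_x(\lambda) = \tau \big( 1_{(\lambda,\infty)}(|x|) \big), \qquad \rk x = \n_x(0), \qquad \|x\|_{1,\infty} = \sup_{\lambda>0} \lambda \, \n_x(\lambda),$$
and let $\mu_t(x)$ be the generalized singular values. We shall use that
$$\n_{x+y}(s+t) \le \n_x(s) + \n_y(t) \quad (s,t \ge 0), \qquad \rk(axb) \le \rk x,$$
and that $\tau(e|x|^2) \le \int_0^{\tau(e)} \mu_t(x)^2 \, dt$ for every projection $e$. Define
$$K_x(\lambda) = \tau \Big( \min \Big\{ \frac{|x|}{\lambda}, \frac{|x|^2}{\lambda^2} \Big\} \Big).$$
Then $K_x(\lambda) \le \|x\|_1/\lambda$ and $K_x(2\lambda) \le \frac12 K_x(\lambda)$. Moreover
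\begin{equation} \label{Kint}
\int_0^\infty \lambda^{q-1} K_x(\lambda) \, d\lambda = \Big( \frac{1}{q-1} + \frac{1}{2-q} \Big) \|x\|_q^q \qquad (1<q<2).
\end{equation}
Hence, if $\n_y(2\lambda) \lesssim K_x(\lambda)$ for all $\lambda>0$, we have
\begin{equation} \label{Kcons}
\|y\|_{1,\infty} \lesssim \|x\|_1 \qquad \mbox{and} \qquad \|y\|_q \lesssim \frac{1}{q-1} \|x\|_q \quad \big( 1 < q \le \tfrac32 \big).
\end{equation}

For a tuple $F = (F_1, \ldots, F_n)$ put $|F|_c = (\sum_i F_i^*F_i)^{1/2}$ and $|F|_r = (\sum_i F_iF_i^*)^{1/2}$. Their $L_p$-norms are the norms of $F$ in $C_p$ and $R_p$. As usual, $RC_p = R_p + C_p$ for $p \le 2$ and $RC_p = R_p \cap C_p$ for $p \ge 2$.

\subsection{Conditionally negative kernels}

A kernel $\psi$ on $\Omega$ is called \emph{conditionally negative} when $\psi = d^2$ for a Hilbertian $d$. By Schoenberg's theorems \cite{Sc}, these kernels form a convex cone closed under pointwise limits. With $\psi$, the cone contains $1-e^{-t\psi}$ for $t>0$ and $\psi^\gamma$ for $0<\gamma \le 1$. In particular, a Hilbertian pseudometric is itself conditionally negative.

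To be precise about the multiplier norm, $\|M\|_{\Mp{p}}$ is the supremum of the norms of $\mathrm{id} \otimes S_M$ on $L_p(\M \otimes \mathcal{B}(\ell_2(\Sigma)))$, over finite $\Sigma \subset \Omega$ and semifinite $\M$. It is submultiplicative, $\|M\|_{\Mp{2}} = \|M\|_\infty$, and the $\Mp{p}$-norm of $M(j,k)$ equals the $\Mp{p'}$-norm of $M(k,j)$. By density, it suffices to work in the \emph{matrix model}
$$\N = \M \otimes \mathcal{B}(\ell_2(\Omega)), \qquad \Omega \mbox{ finite}, \qquad \tau(1) < \infty.$$
There we identify a function $h$ on $\Omega$ with a diagonal matrix. Thus $\delta_h = [h,\cdot \,]$ is the Schur multiplier with symbol $h(j) - h(k)$. Given $u: \Omega \to \R^n$ with coordinates $h_1, \ldots, h_n$, we write
$$\delta_i = \delta_{h_i}, \qquad \nabla_u X = (\delta_1 X, \ldots, \delta_n X), \qquad L_u = \sum_i \delta_i^2.$$
The symbol of $L_u$ is $d(j,k)^2 = |u_j - u_k|^2$. Theorem A of \cite{GPPR}, applied to $S_d(X)$, states that
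\begin{equation} \label{RS}
c_{p'}^{-1} \|S_d(X)\|_p \lesssim \|\nabla_u X\|_{RC_p} \lesssim c_p \|S_d(X)\|_p, \qquad c_p = \max \big\{ p, (p')^{\frac32} \big\},
\end{equation}
for $1<p<\infty$.

\subsection{Reduction to the matrix model}

For a commuting self-adjoint tuple $A$ in $\M$ and $X \in \M$, put $\nabla_A X = ([A_i,X])_i$ and $L_A X = \sum_i [A_i,[A_i,X]]$. All our commutator inequalities have the form
\begin{equation} \label{form}
\|D(X)\| \le c \, \|D'(X)\|.
\end{equation}
Here each component of $D(X)$ is a finite sum of terms $[g(A),X] \, g'(A)$ with $g,g'$ continuous, and $D'$ is $\nabla_A$ or $L_A$. The left norm is that of $L_p$ or $RC_p$ with $1<p<\infty$, or of $L_{1,\infty}$, in which case $p=1$. The right norm is that of $L_p$, $C_p$ or $RC_p$, or a sum of $L_p$-norms of the components with positive weights.

\begin{lemma} \label{reduction}
If \eqref{form} holds for diagonal tuples in the matrix model, it holds with constant $2c$ for all $A$ and all $X \in \M$.
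\end{lemma}

\begin{proof}
By density it holds for diagonal tuples and $X \in L_p(\M \otimes \mathcal{B}(\ell_2(\Omega)))$, with $\M$ semifinite. Suppose that $A$ has finite joint spectrum $\Omega \subset \R^n$, with spectral projections $E_j$. Then $X \mapsto \sum_{j,k} E_j X E_k \otimes e_{jk}$ is a trace preserving isomorphism of $\M$ onto a corner of $\M \otimes \mathcal{B}(\ell_2(\Omega))$. It carries $g(A)Xg'(A)$ to the corresponding product with diagonal matrices. So \eqref{form} holds for such $A$ and $X \in L_p(\M)$. Approximating $A$ in norm by commuting tuples with finite spectrum, we get it for all $A$ and $X \in L_p(\M)$.

Now let $X \in \M$ with $\|D'(X)\|$ finite. Let $\gamma$ be a standard gaussian vector in $\R^n$ and put
$$P_t X = \mathbf{E} \big( e^{\ii \sqrt{t} \la \gamma,A \ra} X e^{-\ii \sqrt{t} \la \gamma,A \ra} \big), \qquad X_t = X - P_t X.$$
We have $X_t \in L_p(\M)$. This follows from $\|e^{\ii H} X e^{-\ii H} - X\|_p \le \|[H,X]\|_p$ if $D' = \nabla_A$, and from $X_t = \frac12 \int_0^t P_s L_A X \, ds$ if $D' = L_A$. Since $P_t$ commutes with $D'$ and is an average of unitary conjugations, $\|D'(X_t)\| \le 2 \|D'(X)\|$.

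Gaussian integration by parts gives $\|[A_i, P_t X]\|_\infty \le t^{-1/2} \|X\|_\infty$. Hence $[g(A), P_tX] \to 0$ in norm as $t \to \infty$, first for polynomials $g$ and then for continuous $g$. Therefore $D(X_t) \to D(X)$ in the operator norm. We conclude by Fatou's lemma for singular values, or by weak compactness in the case of $RC_p$.
\end{proof}

\section{\bf \large Endpoint inequalities}

In this section we prove Theorem A. We work in the matrix model $\N$ unless stated otherwise.

\subsection{An obstacle problem}

The next lemma is an operator form of the decomposition in \cite{OSS}. The $L_1$-estimate in its proof goes back to Br\'ezis and Strauss \cite{BS}. Further commutative uses of the decomposition can be found in \cite{Ou}.

\begin{lemma} \label{obstacle}
Let $u = (h_1, \ldots, h_n): \Omega \to \R^n$, $x \in \N$ and $\eps, \lambda > 0$. There are $g,v \in \N$ with
$$x = g + (\eps + L_u) v$$
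such that, if $e'$ and $e$ are the left and right supports of $v$,
\begin{itemize}
\item[i)] $\rk v \le K_x(\lambda)$ and $\|g\|_2^2 \le 2 \lambda^2 K_x(\lambda)$,
\item[ii)] $\sum_i \big( \| e'^\perp h_i |v^*|^{\frac12} \|_2^2 + \| \, |v|^{\frac12} h_i e^\perp \|_2^2 \big) \le \lambda K_x(\lambda)$.
\end{itemize}
If $\lambda \ge \|x\|_\infty$, then $v=0$.
\end{lemma}

\begin{proof}
Write $x = x_0 + x_1$ with $x_1 = x 1_{(\lambda,\infty)}(|x|)$, so that $\lambda^2 K_x(\lambda) = \|x_0\|_2^2 + \lambda \|x_1\|_1$. The functional
$$y \mapsto \tfrac12 \la y, (\eps + L_u) y \ra - \Re \la x_1, y \ra + \lambda \|y\|_1$$
is continuous, strictly convex and coercive on $L_2(\N)$. Let $v$ be its minimizer, which is $0$ if $x_1=0$, and put $\mu = x_1 - (\eps + L_u)v$. Minimality means that $\Re \la \mu, y-v \ra \le \lambda (\|y\|_1 - \|v\|_1)$ for all $y$. Equivalently,
$$\|\mu\|_\infty \le \lambda \qquad \mbox{and} \qquad \Re \la \mu, v \ra = \lambda \|v\|_1.$$
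As $\Omega$ is finite, $(\eps + L_u)^{-1}$ is bounded on $\N$, so $v \in \N$.

Let $v = \omega |v|$ be the polar decomposition. Expanding the square, we get
$$\big\| (\mu - \lambda \omega) |v|^{\frac12} \big\|_2^2 \le 2 \lambda^2 \|v\|_1 - 2 \lambda \Re \la \mu,v \ra = 0.$$
Thus $\mu e = \lambda \omega$, and in the same way $e' \mu = \lambda \omega$. It follows that $\mu = \lambda \omega + e'^\perp \mu e^\perp$. In particular $\lambda \rk v \le \|\mu\|_1$, and the polar part $w$ of $\mu$ satisfies $w^*v = |v|$ and $vw^* = |v^*|$.

For any contraction $w$ with these two properties and any self-adjoint $h$, the identity $v = |v^*|^{1/2} \omega |v|^{1/2}$ gives
\begin{equation} \label{accretive}
\Re \big\la w, [h,[h,v]] \big\ra = \big\| h |v^*|^{\frac12} \big\|_2^2 + \big\| \, |v|^{\frac12} h \big\|_2^2 - 2 \Re \tau \big( w^* h |v^*|^{\frac12} \omega |v|^{\frac12} h \big).
\end{equation}
This is nonnegative by the Cauchy-Schwarz inequality. With $w$ the polar part of $\mu$, we obtain
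$$\|\mu\|_1 = \Re \la w, x_1 \ra - \Re \la w, (\eps + L_u) v \ra \le \|x_1\|_1.$$
So $\|\mu\|_2^2 \le \lambda \|x_1\|_1$, and i) holds with $g = x_0 + \mu$.

Next take $w = \omega$ in \eqref{accretive}. Since $\omega^* = e \omega^* e'$, the last term there is at most $\|e' h |v^*|^{1/2}\|_2^2 + \| \, |v|^{1/2} h e\|_2^2$ in absolute value. Summing over $h = h_i$, we see that the left side of ii) is bounded by
$$\Re \la \omega, L_u v \ra = \Re \la \omega, x_1 \ra - \lambda \rk v - \eps \|v\|_1 \le \|x_1\|_1. \qedhere$$
\end{proof}

Our first application is Theorem B1 i) for linear maps $a$ and $b$.

\begin{proposition} \label{linear}
Let $u = (h_1, \ldots, h_n): \Omega \to \R^n$ and let $\Lambda$ be a complex $n \times n$ matrix of norm at most $1$. Assume that
$$N(j,k) = \sum_{i,l} \Lambda_{il} h_i(j) h_l(k) + \alpha_j + \beta_k$$
satisfies $|N(j,k)| \le |u_j - u_k|^2$. Then $M(j,k) = N(j,k)/|u_j-u_k|^2$ satisfies
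$$\|S_M(x)\|_{1,\infty} \lesssim \|x\|_1 \qquad \mbox{and} \qquad \|M\|_{\Mp{p}} \lesssim p^* \quad (1<p<\infty).$$
\end{proposition}

\begin{proof}
Put $M_\eps(j,k) = N(j,k)/(\eps + |u_j-u_k|^2)$ and decompose $x$ as in Lemma \ref{obstacle}. Then
$$S_{M_\eps}(x) = S_{M_\eps}(g) + S_N(v), \qquad \|S_{M_\eps}(g)\|_2^2 \le 2 \lambda^2 K_x(\lambda).$$
The operator $S_N(v)$ differs from $z = e'^\perp S_N(v) e^\perp$ by an element of rank at most $2 K_x(\lambda)$. The terms $\alpha v$ and $v \beta$ do not contribute to $z$, so
$$z = \sum_{i,l} \Lambda_{il} \big( e'^\perp h_i |v^*|^{\frac12} \big) \omega \big( |v|^{\frac12} h_l e^\perp \big).$$
This is the product of a row, a contraction and a column. By Lemma \ref{obstacle} ii), $\|z\|_1 \le \lambda K_x(\lambda)$. Chebyshev's inequality now gives $\n_{S_{M_\eps}(x)}(2\lambda) \le 5 K_x(\lambda)$.

Let $\eps \to 0$ and use \eqref{Kcons}. This proves the weak type bound and the case $p \le \frac32$. The transposed symbol has the same form, so duality gives the case $p \ge 3$. Interpolation gives the remaining values of $p$.
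\end{proof}

\begin{corollary} \label{twosymbols}
Let $\psi, \psi'$ be conditionally negative and let $|f(j) - f(k)| \le \psi(j,k)$. Then
$$\Big\| \frac{f(j) - f(k)}{\psi(j,k)} \Big\|_{\Mp{p}} \lesssim p^* \qquad \mbox{and} \qquad \Big\| \frac{\psi}{\psi + \psi'} \Big\|_{\Mp{p}} \lesssim p^*.$$
\end{corollary}

\begin{proof}
Write $\psi(j,k) = |u_j - u_k|^2$ and $\psi'(j,k) = |u'_j - u'_k|^2$. For the first symbol take $\Lambda = 0$. For the second, use the map $(u,u')$ and the identity $\psi(j,k) = -2 \la u_j,u_k \ra + |u_j|^2 + |u_k|^2$.
\end{proof}

\subsection{A div-curl lemma}

A sum of $n$ operators which factor through a projection $e$ can have rank $n \tau(e)$. We show that an approximate symmetry prevents this.

\begin{lemma} \label{divcurl}
Let $e \in \N$ be a projection and let $\alpha_i, \beta_i \in \N$ with $\alpha_i = \alpha_i e$ for $1 \le i \le n$. For every $\eta > 0$ we can write $\sum_i \alpha_i \beta_i = y+z$ with
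$$\rk y \le 6 \tau(e) \qquad \mbox{and} \qquad \|z\|_2^2 \le 2 \sum_{i,l} \|\alpha_i \beta_l - \alpha_l \beta_i\|_2^2 + \eta.$$
\end{lemma}

\begin{proof}
We first rescale the $\alpha_i$ so that they form both a row and a column contraction. Fix $\eps>0$. For $0 \le Q \le 1$ put
$$\Sigma(Q) = \eps + \sum_i \alpha_i^* Q \alpha_i, \qquad \Psi(Q) = \Big( 1 + \sum_i \alpha_i \Sigma(Q)^{-1} \alpha_i^* \Big)^{-1}.$$
The map $\Psi$ preserves order, it is strongly continuous, and $\Psi(1) \le 1$. So the iterates $\Psi^m(1)$ decrease to a fixed point $Q$, which is invertible. Let $\Sigma = \Sigma(Q)$ and
$$a_i = Q^{\frac12} \alpha_i \Sigma^{-\frac12}, \qquad b_i = \Sigma^{\frac12} \beta_i.$$
Then $a_i b_l = Q^{1/2} \alpha_i \beta_l$. The two equations for $Q$ and $\Sigma$ read
$$\sum_i a_i a_i^* = 1-Q, \qquad \sum_i a_i^* a_i = 1 - \eps \Sigma^{-1} \le e.$$
Taking traces, we get $\tau(1-Q) \le \tau(e)$.

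Consider the self-adjoint matrix $T \in M_n(\N)$ with entries $T_{li} = a_i^* a_l$. It satisfies
$$\|T\|_2^2 = \sum_{i,l} \tau(a_l^* a_i a_i^* a_l) = \tau \big( (1-Q)^2 \big) \le \tau(e).$$
Hence $\Pi = 1_{(1/2,\infty)}(T)$ has trace at most $4 \tau(e)$. For any column $c = (c_l)$ over $L_2(\N)$, expanding the square gives
$$\sum_{i,l} \|a_i c_l - a_l c_i\|_2^2 = 2 \big\la c, (1-T) c \big\ra - 2 \eps \sum_l \|\Sigma^{-\frac12} c_l\|_2^2.$$
In particular $T \le 1$, and therefore $\Pi^\perp \le 2(1-T)$. Taking $c = b$ and using $Q \le 1$, we obtain
$$\|\Pi^\perp b\|_2^2 \le \sum_{i,l} \|\alpha_i \beta_l - \alpha_l \beta_i\|_2^2 + 2 \eps \sum_l \|\beta_l\|_2^2.$$

Let $a$ be the row $(a_1, \ldots, a_n)$. It is a contraction, and $ab = Q^{1/2} \sum_i \alpha_i \beta_i$. The projection $P = 1_{[1/2,1]}(Q)$ satisfies $\tau(P^\perp) \le 2 \tau(1-Q) \le 2\tau(e)$ and $\|Q^{-1/2} P\| \le \sqrt2$. The lemma follows, for $\eps$ small enough, with
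$$y = P^\perp \sum_i \alpha_i \beta_i + Q^{-\frac12} P a \Pi b, \qquad z = Q^{-\frac12} P a \Pi^\perp b. \qedhere$$
\end{proof}

\begin{remark}
The equation $Q = \Psi(Q)$ is of the type satisfied by operator-valued semicircular elements \cite{HRS}. The way we use it is borrowed from operator scaling \cite{Gu} and from the reweighting of leverage scores in \cite{CLM}.
\end{remark}

\subsection{Operator Lipschitz functions}

Theorem A is a special case of the following commutator estimates.

\begin{theorem} \label{commutators}
Let $A$ be a commuting self-adjoint $n$-tuple in a semifinite algebra $\M$ and let $X \in \M$. If $f: \R^n \to \R$ satisfies $\|f\|_\lip \le 1$, then
\begin{align*}
\|[f(A),X]\|_{1,\infty} & \lesssim \|\nabla_A X\|_{C_1}, \\
\|[f(A),X]\|_p & \lesssim p^* \|\nabla_A X\|_{C_p} && (1 < p \le 2), \\
\|[f(A),X]\|_p & \lesssim p^* \|\nabla_A X\|_{RC_p} && (2 \le p < \infty).
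\end{align*}
\end{theorem}

\begin{proof}
By Lemma \ref{reduction} we work in the matrix model, with $A = u = (h_1, \ldots, h_n)$. We write $f$ for $f \circ u$ and put
$$L = L_u, \qquad R = (\eps + L)^{-1}, \qquad F = \nabla_u X, \qquad T_i = \delta_f \delta_i R.$$
All these multipliers commute. The symbols of the $T_i$ form a vector of Euclidean norm at most $1$. As $\eps \to 0$, the element
$$Z = \delta_f L R X = \sum_i T_i F_i$$
converges in norm to $\delta_f X$. So it suffices to estimate $Z$ uniformly in $\eps$.

\vskip3pt
\noindent \emph{The endpoint and the case $p \le \frac32$.} Fix $\lambda>0$ and let $K = K_{|F|_c}(\lambda)$. Apply Lemma \ref{obstacle}, with $\M \otimes M_n$ in place of $\M$, to the column $\sum_i F_i \otimes e_{i1}$. Multiply the decomposition on the right by $1 \otimes e_{11}$. We obtain $g_i, V_i \in \N$ and a projection $e_0 \in \N$ with
$$F_i = g_i + (\eps + L) V_i, \qquad V_i = V_i e_0, \qquad \tau(e_0) \le K, \qquad G^2 := \sum_i \|g_i\|_2^2 \le 2 \lambda^2 K.$$
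Put $U_i = \delta_f V_i$. Let $e$ be the supremum of $e_0$ and the right support of $e_0 f$. Then $U_i = U_i e$ and $\tau(e) \le 2K$. We have
$$Z = \sum_i T_i g_i + \sum_i \delta_i U_i, \qquad \Big\| \sum_i T_i g_i \Big\|_2 \le G.$$

Now we use that $F$ is a gradient. Since $\delta_i F_l = \delta_l F_i$ and $V_i = R(F_i - g_i)$,
$$\delta_i U_l - \delta_l U_i = T_l g_i - T_i g_l.$$
For $t \in \R^n$ and vectors $\xi_i$ in a Hilbert space, $\sum_{i,l} \|t_l \xi_i - t_i \xi_l\|^2 \le 2 |t|^2 \sum_i \|\xi_i\|^2$. Applying this to each matrix entry, we get
$$\sum_{i,l} \|\delta_i U_l - \delta_l U_i\|_2^2 \le 2G^2.$$
Take $\alpha_i = U_i$ and $\beta_i = h_i e^\perp$. Since $U_l e^\perp = 0$, we have $\alpha_l \beta_i = -(\delta_i U_l) e^\perp$. Lemma \ref{divcurl} therefore writes $(\sum_i \delta_i U_i) e^\perp$ as the sum of an element of rank at most $6 \tau(e)$ and an element of $L_2$-norm at most $(4G^2 + \eta)^{1/2}$. The remaining term $(\sum_i \delta_i U_i) e$ has rank at most $\tau(e)$. Letting $\eta \to 0$, we conclude that
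$$\n_Z(\lambda) \le 7 \tau(e) + 9 \lambda^{-2} G^2 \le 32 \, K_{|F|_c}(\lambda).$$
By \eqref{Kcons}, this proves the first inequality, and the second for $p \le \frac32$.

\vskip3pt
\noindent \emph{The case $p \ge 3$.} Let $q = p'$ and $0 \neq Y \in \N$. We have to estimate $\la Y,Z \ra = \sum_i \la T_i Y, F_i \ra$. For $m \in \Z$, put $K_m = K_Y(2^m)$ and let $Y = g_m + (\eps+L) v_m$ be the decomposition of Lemma \ref{obstacle} at level $2^m$. Then $g_m = Y$ for large $m$, and $g_m \to 0$ in $L_2$ as $m \to -\infty$. Therefore
$$T_i Y = \sum_m T_i (g_{m+1} - g_m) = \sum_m \delta_i w_m, \qquad w_m = \delta_f (v_m - v_{m+1}).$$
Since $K_{m+1} \le \frac12 K_m$, we have
$$\rk w_m \le 3 K_m \qquad \mbox{and} \qquad \sum_i \|\delta_i w_m\|_2^2 \le \|g_{m+1} - g_m\|_2^2 \lesssim 4^m K_m.$$
If $e'$ and $e$ are the left and right supports of $w_m$, then $e'^\perp (\delta_i w_m) e^\perp = 0$. Hence
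$$\Big| \sum_i \la \delta_i w_m, F_i \ra \Big| \lesssim 2^m K_m^{\frac12} \Big( \tau \big( e' |F|_r^2 \big)^{\frac12} + \tau \big( e |F|_c^2 \big)^{\frac12} \Big) \lesssim 2^m K_m \, \phi(K_m),$$
where $\phi$ is the nonincreasing function
$$\phi(t) = \Big( \frac1t \int_0^t \big( \mu_s(|F|_r) + \mu_s(|F|_c) \big)^2 ds \Big)^{\frac12}.$$
By H\"older's inequality,
$$|\la Y,Z \ra| \lesssim \Big( \sum_m 2^{mq} K_m \Big)^{\frac1q} \Big( \sum_m K_m \phi(K_m)^p \Big)^{\frac1p}.$$
The first factor is $\lesssim p \|Y\|_q$ by \eqref{Kint}. The intervals $(K_m/2, K_m]$ are disjoint, so the second factor is at most $2 \|\phi\|_{L_p(0,\infty)}$. Hardy's inequality in $L_{p/2}$ gives $\|\phi\|_p \lesssim \|F\|_{RC_p}$. Thus $\|Z\|_p \lesssim p \|F\|_{RC_p}$.

\vskip3pt
\noindent \emph{The case $\frac32 \le p \le 3$.} The distance $d(j,k) = |u_j - u_k|$ is conditionally negative. Corollary \ref{twosymbols} and \eqref{RS} give $\|\delta_f X\|_p \lesssim \|S_d(X)\|_p \lesssim \|F\|_{RC_p}$. For $p \le 2$ the last norm is at most $\|F\|_{C_p}$.
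\end{proof}

\begin{proof}[\bf Proof of Theorem A]
Apply Theorem \ref{commutators} in $\M \otimes M_2$ to the tuple $(A_i \oplus B_i)_i$ and $X = 1 \otimes e_{12}$. The commutators are $(f(A) - f(B)) \otimes e_{12}$ and $(A_i - B_i) \otimes e_{12}$. Since $A_i - B_i$ is self-adjoint, the row and column norms of the gradient both equal the norm of $|A-B|$.
\end{proof}

\begin{remark}
We do not know whether $C_1$ can be replaced by $R_1 + C_1$ in Theorem \ref{commutators}. For $p>1$, Corollary \ref{more} below gives the $RC_p$-estimate, with a larger constant.
\end{remark}

\section{\bf \large Lipschitz criteria for Schur multipliers}

\subsection{Comparison of Hilbertian metrics}

The passage from linear to Lipschitz maps goes through imaginary powers. These were applied to divided differences on the line in \cite{PS}, and in combination with the three lines lemma in \cite[Remark 3.4]{GPPR}. We set $0^z = 0$.

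\begin{lemma} \label{bip}
If $d$ is Hilbertian, then $\|d^{\ii s}\|_{\Mp{p}} \lesssim p^* (1+|s|) e^{\pi |s|/4}$ for all $s \in \R$.
\end{lemma}

\begin{proof}
For a bounded measurable function $\phi$ put
$$\psi_\phi = \int_0^\infty \big( 1 - e^{-td^2} \big) \phi(t) \, t^{-\frac32} \, dt.$$
If $0 \le \phi \le 1$, then $\psi_\phi$ and $\psi_{1-\phi}$ are conditionally negative, and their sum is $2 \sqrt{\pi} \, d$. Corollary \ref{twosymbols} and linearity give $\|\psi_\phi/d\|_{\Mp{p}} \lesssim p^* \|\phi\|_\infty$ for every $\phi$.

Take $\phi(t) = t^{-\ii s/2}$ and $z = (1+\ii s)/2$. Then $\psi_\phi = z^{-1} \Gamma(1-z) \, d^{1+\ii s}$, and $|\Gamma(1-z)|^2 = \pi/\cosh(\pi s/2)$. The estimate follows.
\end{proof}

\begin{lemma} \label{comparison}
If $d_1 \le d_2$ are Hilbertian and $\gamma>0$, then
$$\big\| (d_1/d_2)^\gamma \big\|_{\Mp{p}} \le c(\gamma) \, (p^*)^{2+\gamma} \qquad (1<p<\infty).$$
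\end{lemma}

\begin{proof}
The symbol is symmetric and bounded by $1$, so we may assume $p>2$. We use that \emph{all} positive powers of $d_1/d_2$ are contractive on $L_2$. Put $\rho = \gamma(p-1)$ and consider, on the strip $0 \le \Re z \le \rho$, the bounded analytic family of symbols
$$M_z = \frac{\Gamma(1+z)}{(1+z)^3} \Big( \frac{d_1}{d_2} \Big)^z.$$
We have $|\Gamma(1+\ii s)| \lesssim (1+|s|)^{1/2} e^{-\pi|s|/2}$. Lemma \ref{bip}, applied to $d_1$ and $d_2$, gives $\|M_{\ii s}\|_{\Mp{2p}} \lesssim p^2$. On the other edge,
$$\|M_{\rho + \ii s}\|_{\Mp{2}} \le \Gamma(1+\rho) \le (1+\rho)^\rho.$$
With $\eta = 1/(p-1)$ we have $\frac1p = \frac{1-\eta}{2p} + \frac{\eta}{2}$ and $\eta \rho = \gamma$. Stein's interpolation theorem gives $\|M_\gamma\|_{\Mp{p}} \lesssim p^2 (1+\rho)^\gamma$.
\end{proof}

\begin{proof}[\bf Proof of Theorem B1]
The first estimate in ii) is Corollary \ref{twosymbols} with $\psi = \|f\|_\lip d$. The second is Lemma \ref{comparison} with $\gamma=1$, $d_1(j,k) = \|\Phi(j) - \Phi(k)\|$ and $d_2 = \|\Phi\|_\lip d$.

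In i), boundedness of $M$ is clearly necessary. For the converse, we may assume that $\Omega$ is finite and $\|M\|_\infty + \|a\|_\lip \|b\|_\lip \le 1$. Replacing $(a,b)$ by $(ta, b/t)$, we may assume that $a$ and $b$ are $1$-Lipschitz. Write $d(j,k) = |u_j - u_k|$ and let $w = (u,a,b)$, viewed as a map into a real Euclidean space. The pseudometric $d_w(j,k) = |w_j - w_k|$ satisfies $d \le d_w \le \sqrt3 \, d$.

The kernel $\la a_j, b_k \ra$ is a bilinear form in $w_j$ and $w_k$ whose matrix has norm at most $2$. If $N$ denotes the numerator of $M$, Proposition \ref{linear} therefore applies to $N/2$ and $w$. Finally,
$$M = \frac{N}{d_w^2} \cdot \Big( \frac{d_w}{d} \Big)^2.$$
The first factor has norm $\lesssim p^*$. The second has norm $\lesssim (p^*)^4$, by Lemma \ref{comparison}.
\end{proof}

\begin{remark}
Lemma \ref{comparison} fails for general metrics, even if only one of the two is allowed to be non-Hilbertian. Indeed, every symmetric kernel which vanishes on the diagonal and takes values in $[1,2]$ elsewhere is a metric, and its quotients with the discrete metric are essentially arbitrary symmetric symbols. We do not know whether the powers $3$ and $5$ in Theorem B1 are optimal, nor whether part i) has a weak type endpoint.
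\end{remark}

Here are three further consequences in perturbation theory. As in Theorem A, each has a version for two tuples.

\begin{corollary} \label{more}
Let $A$ be a commuting self-adjoint $n$-tuple in a semifinite algebra $\M$, let $X \in \M$ and $1<p<\infty$. The following hold with constants independent of $n$ and $m$.
\begin{itemize}
\item[i)] If $\Phi: \R^n \to \R^m$ is Lipschitz, then
$$\|\nabla_{\Phi(A)} X\|_{RC_p} \lesssim_p \|\Phi\|_\lip \|\nabla_A X\|_{RC_p}.$$
\item[ii)] If $f: \R^n \to \R$ is Lipschitz, then
$$\|[f(A),X]\|_p \lesssim (p^*)^2 \sum_i \|\partial_i f\|_\infty \|[A_i,X]\|_p.$$
\item[iii)] If $f: \R^n \to \R$ has Lipschitz gradient, then
$$\Big\| [f(A),X] - \sum_i [A_i,X] \, \partial_i f(A) \Big\|_p \lesssim_p \|\nabla f\|_\lip \Big\| \sum_i [A_i,[A_i,X]] \Big\|_p.$$
\end{itemize}
\end{corollary}

\begin{proof}
We use Lemma \ref{reduction}, so the index set is a finite subset of $\R^n$. For i), apply \eqref{RS} to $\Phi(A)$, then Theorem B1 ii), and then \eqref{RS} to $A$.

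For ii), discard the variables on which $f$ does not depend. The kernel $\psi(x,y) = \sum_i \|\partial_i f\|_\infty |x_i - y_i|$ is conditionally negative and dominates $|f(x)-f(y)|$. Corollary \ref{twosymbols} gives $\|[f(A),X]\|_p \lesssim p^* \|S_\psi(X)\|_p$. It remains to apply the same corollary to each symbol $(x_i-y_i)/|x_i-y_i|$.

In iii), the left side is $\|S_N(X)\|_p$, where $N(x,y) = f(x) - f(y) - \la x-y, \nabla f(y) \ra$. This has the form required in Theorem B1 i), with $a_x = x$ and $b_y = -\nabla f(y)$. Moreover $|N(x,y)| \le \frac12 \|\nabla f\|_\lip |x-y|^2$.
\end{proof}

\subsection{Multipliers of H\"ormander-Mikhlin type}

We now sum over scales.

\begin{proof}[\bf Proof of Theorem B2]
The series converges pointwise, so we may assume that $\Omega$ is finite and that only finitely many $M_m$ are nonzero. The hypotheses are stable under transposition. By duality and interpolation it suffices to treat $p \ge 3$. Put
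$$N_z = \sum_m 2^{mz} M_m.$$
The size condition gives $|N_z| \le c(\theta) \, d^{\Re z}$ for $|\Re z| \le \theta/2$. In particular, $N_z d^{-z}$ is bounded in $\Mp{2}$ on the line $\Re z = -\theta/2$.

Let $\sigma = \theta/(2p-4)$, so that $0 < \sigma \le \theta/2$. For $z = \sigma + \ii s$ we have $N_z(j,k) = \la a_j, b_k \ra$, where
$$a = \big( 2^{m\sigma/2} a^m \big)_m, \qquad b = \big( 2^{m\sigma/2 + \ii m s} b^m \big)_m.$$
These maps satisfy
$$\|a_j - a_k\|^2 \le \sum_m 2^{m\sigma} \min \big\{ 4, (2^{-m} d(j,k))^{2\theta} \big\} \le c(p,\theta) \, d(j,k)^\sigma,$$
and the same bound holds for $b$. So they are Lipschitz for the Hilbertian pseudometric $d^{\sigma/2}$. Theorem B1 i) bounds $N_z d^{-\sigma}$ in $\Mp{2p}$, uniformly in $s$. With Lemma \ref{bip} we get
$$\|N_z d^{-z}\|_{\Mp{2p}} \le c(p,\theta) \, e^{|s|} \qquad \mbox{for} \quad z = \sigma + \ii s.$$

Apply Stein's interpolation theorem to $e^{z^2} N_z d^{-z}$ on the strip $-\theta/2 \le \Re z \le \sigma$. At $z=0$ the left edge has weight $\sigma/(\sigma + \theta/2) = 1/(p-1)$. This bounds $N_0$ in $\Mp{p}$.
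\end{proof}

\subsection{Trigonometric symbols}

For a bounded continuous function $m$ on $\R^n$, the norm of the Fourier multiplier $m(D)$ on $L_p(\R^n)$ is at most $\|m(\xi - \xi')\|_{\Mp{p}}$. This follows from \cite[Theorem 1.19]{LdlS} and the transference theorem of \cite{CdlS,NR}. A \emph{L\'evy exponent} is a continuous function $\varphi$ such that $\varphi(0)=0$ and $e^{-t\varphi}$ is positive definite for all $t>0$.

\begin{corollary} \label{fourier}
Let $1<p<\infty$. The following hold with constants independent of $n$.
\begin{itemize}
\item[i)] If $\varphi, \psi$ are L\'evy exponents on $\R^n$ with $\psi$ real and $|\varphi| \le \psi$, then
$$\|\varphi(D) w\|_p \lesssim (p^*)^5 \|\psi(D) w\|_p \qquad \mbox{for} \quad w \in \mathcal{C}_c^\infty(\R^n).$$
\item[ii)] Let $0<\theta \le 1$ and let $\nu_m$ be finitely many complex measures with $\|\nu_m\| \le 1$. Assume that for all $\xi \in \R^n$
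$$\int |\la \xi,y \ra|^{2\theta} \, d|\nu_m|(y) \le |2^{-m} \xi|^{2\theta}, \qquad |\widehat{\nu}_m(\xi)| \le \min \big\{ |2^{-m} \xi|, |2^{-m}\xi|^{-1} \big\}^\theta.$$
Then $\|\sum_m \nu_m * w\|_p \le c(p,\theta) \|w\|_p$.
\end{itemize}
\end{corollary}

\begin{proof}
For i), the kernel $\varphi(\xi) + \varphi(-\xi') - \varphi(\xi-\xi')$ is positive definite. Write it as $\la a_\xi, a_{\xi'} \ra$. Then
$$\|a_\xi - a_{\xi'}\|^2 = 2 \Re \varphi(\xi-\xi') \le 2 \psi(\xi - \xi').$$
So Theorem B1 i) applies to $\varphi/\psi$, with $d^2 = \psi(\xi-\xi')$. The symbol $\eps/(\eps+\psi)$ is an average of characters, and thus contractive. Hence the continuous symbols $\varphi/(\eps+\psi)$ have norm $\lesssim (p^*)^5$. Apply them to $(\eps + \psi(D))w$ and let $\eps \to 0$.

For ii), take $a^m_\xi = \frac12 e^{\ii \la \xi, \cdot \ra}$ and $b^m_\xi = a^m_\xi \, d\nu_m/d|\nu_m|$ in $L_2(|\nu_m|)$. Since $|e^{\ii t} - 1| \le 2|t|^\theta$, the vectors $\frac12 a^m$ and $\frac12 b^m$ satisfy the hypotheses of Theorem B2, with $M_m(\xi,\xi') = \frac{1}{16} \widehat{\nu}_m(\xi - \xi')$.
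\end{proof}

\begin{remark}
Part ii) is a dimension-free relative of the theorem of Duoandikoetxea and Rubio de Francia \cite{DR}. Their hypothesis on the maximal function of the measures $|\nu_m|$ is replaced by a moment bound on one-dimensional marginals.
\end{remark}

\end{document}
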